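# Ramanujan surfaces exist in every large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $g$ we construct a closed orientable hyperbolic surface of genus $g$ whose first positive Laplace eigenvalue is strictly greater than $1/4$. It can be taken to be a Belyi surface.

## 1. Introduction

Let $0=\lambda_0\le\lambda_1\le\cdots$ be the Laplace eigenvalues of a closed hyperbolic surface. By results of Huber and Cheng, $\limsup\lambda_1\le 1/4$ as the genus tends to infinity. A surface with $\lambda_1\ge1/4$ is called *Ramanujan*.

Brooks and Makover [BM] proved that random Belyi surfaces have a uniform spectral gap. Shen and Wu [SW1] showed that their Cheeger constant is at most $3/(2\pi)+o(1)$. Budzinski, Curien and Petri [BCP2] proved the bound $2/\pi+o(1)$ for all surfaces. So Cheeger's inequality cannot produce Ramanujan surfaces of large genus.

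The best previous results approach $1/4$ from below.

* Hide and Magee [HM] constructed surfaces with $\lambda_1\to1/4$, as conjectured by Buser.
* The bound $\lambda_1\ge 1/4-o(1)$ holds with high probability for Weil–Petersson surfaces (Anantharaman–Monk [AM]) and for random Belyi surfaces (Shen–Wu [SW2]). Magee, Puder and van Handel [MPvH] proved it for the new spectrum of random covers.
* Hide, Macera and Thomas [HMT] obtained $\lambda_1\ge1/4-O(g^{-c})$.

Ramanujan surfaces were known in only finitely many genera. These are listed in [SW2], which asks whether such surfaces exist in every genus. Hatcher and Petri [HP] record their existence in unbounded genus as open. They also show that the double-cover theorem of Marcus, Spielman and Srivastava fails for surfaces.

**Theorem 1.** *There are $c>0$ and $g_0$ such that for every $g\ge g_0$ there is a closed, connected, orientable hyperbolic surface of genus $g$ with*
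$$\lambda_1\ \ge\ \tfrac14+c\,g^{-0.65}.$$

Curves defined over $\overline{\mathbb Q}$ are dense in moduli space, and $\lambda_1$ is continuous. Belyi's theorem therefore gives the following.

**Corollary 2.** *In every sufficiently large genus there is a Belyi surface with $\lambda_1>1/4$.*

We do not compute $g_0$, and we make no claim about the probability of being Ramanujan in the standard random models.

**Method.** We glue $2g-2$ pairs of pants with long cuffs, two cuffs at a time, with uniformly random twists. We follow the Green operator at energy $1/4$ on the cuffs that are still free. With funnels attached to these cuffs, the evolution is exactly critical. A slightly stiffer boundary condition makes it subcritical, but creates a positive error on the diagonal of the Green operator. We cancel the persistent part of this error by disfavouring positively correlated pairs of cuffs for a short time. The correlations then die out, and the last cuffs can be glued arbitrarily.

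Random gluings of long pants were used in [BCP1] to study diameters. For regular graphs, the edge of the spectrum was analysed in [HMY]. Pairing half-edges one at a time while controlling a resolvent, and crossing the threshold by a small bias, is the strategy of the graph construction [O]. We use no result from these papers.

**Conventions.** Put
$$n=6g-6,\quad \ell=\log^3n,\quad \Omega=e^{\sqrt{\log n}},\quad \delta=10^{-5},\quad \gamma=n^{-0.325},\quad\theta=n^{-0.255}.$$
Throughout, $n$ is large and $c,C$ are positive constants. We write $a\lesssim b$ or $a=O_*(b)$ if $|a|\le\Omega^Cb$. This absorbs powers of $\log n$, and $\Omega^C=n^{o(1)}$. *Negligible* means $O(n^{-C})$ for every $C$.

On a single cuff, $|\cdot|$ is the Euclidean or Hilbert–Schmidt norm. We use $\|\cdot\|$ for operator norms and for Euclidean norms over many cuffs. We write $Q[f]=\langle f,Qf\rangle$.

## 2. One pair of pants

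Let $\mathcal P$ be the pair of pants with three cuffs of length $\ell$. Parametrize each cuff by $\mathbb R/\ell\mathbb Z$, with the boundary orientation. Use the orthonormal Fourier basis $e_k$, with frequencies $\xi_k=2\pi k/\ell$. A *multiplier* is an operator diagonal in this basis, and we identify it with its symbol.

Let $H$ be the space of real functions with frequencies $|\xi_k|\le\log^2n$, complexified when convenient. Its dimension is $D\le\log^5n$. An operator $A$ on $H^m$ has blocks $A_{ij}$ with entries $A_{ij}(k,k')$. Multipliers act on $H^m$ blockwise. Put $e=(e_0,\dots,e_0)\in H^m$.

Gluing cuffs $i,j$ with twist $\alpha$ imposes the *matching condition* $f_j=\sigma f_i$, where $\sigma f(t)=f(\alpha-t)$. The involution $\sigma$ commutes with even multipliers. For uniform $\alpha$, the mean $\mathbb E\sigma$ is the projection on $e_0$. Also, $\mathbb E\,\sigma a\sigma$ is the multiplier $k\mapsto a(-k,-k)$.

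For a real symmetric $A$ on $H^m$, define the $D\times D$ matrix
$$\Phi(A)_{kk'}=\frac1m\sum_{i,j}|A_{ij}(-k,k')|^2 .$$
It is symmetric, has nonnegative entries, and commutes with $k\mapsto-k$. For a multiplier $X$,
$$\Phi(A)X=\mathbb E\,\sigma\Big(\frac1m\sum_i(AXA)_{ii}\Big)\sigma.\tag{2.1}$$

### The Green operator

For $s\in[1/2,3/4]$, let $g_s(r)$ be the Green function of the hyperbolic plane at energy $s(1-s)$. It is positive and decreasing, with a logarithmic singularity. For $r\ge1$ we have $g_s\le Ce^{-r/2}$ and $|\partial_sg_s|\le Cre^{-r/2}$.

In a funnel or half-plane, the decaying solution of frequency $\xi$ is $(\cosh r)^{-1/2}P^{1/2-s}_{-1/2+i\xi}(\tanh r)$. Its Dirichlet-to-Neumann multiplier is therefore
$$\Lambda_s(\xi)=2\,\frac{|\Gamma((s+1+i\xi)/2)|^2}{|\Gamma((s+i\xi)/2)|^2},$$
and $g_s(|t|)$ has Fourier transform $1/(2\Lambda_s)$. Put $\Lambda=\Lambda_{1/2}\asymp1+|\xi|$. The reflection formula gives
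$$W:=\partial_s\log\Lambda_s\big|_{s=1/2}=\frac{\pi}{\cosh\pi\xi},\qquad \Lambda W=\frac1\pi\,\big|\Gamma(\tfrac34+\tfrac{i\xi}2)\big|^4.\tag{2.2}$$

Sum $g_s$ over the Fuchsian group of $\mathcal P$. Let $G_s$ be the operator on the three cuffs with this kernel.

The universal cover of $\mathcal P$ is tiled by right-angled hexagons, glued along their short sides (seams) in the pattern of a trivalent tree. Two seams of a hexagon are $\ell/2$ apart, so a ball of radius $r$ meets $O(4^{r/\ell})$ hexagons. In particular the sum converges.

A boundary line is at distance at least $\ell/4$ from the opposite seam of each hexagon along it. So two boundary lines that share no hexagon are at least $\ell/4$ apart. Such pairs contribute $O(e^{-\ell/9})$ to the kernels of $G_s$ and $\partial_sG_s$ at $s=1/2$. By interior elliptic estimates, the same bound holds for their derivatives. Up to this error:

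* $(G_s)_{aa}=(2\Lambda_s)^{-1}$;
* for $a\ne b$, the block $(G_s)_{ab}$ is the periodization of the kernel between two lines joined by a seam.

The Green function at $s=1/2$ with its pole in a funnel is a positive solution on $\mathcal P$. So the first Dirichlet eigenvalue of $\mathcal P$ exceeds $1/4$. Hence
$$\mathcal N_s[f]=\min\Big\{\int_{\mathcal P}|\nabla u|^2-s(1-s)u^2:\ u|_{\partial\mathcal P}=f\Big\}$$
is well defined and analytic in $s(1-s)$. The jump relation for single-layer potentials gives $G_s=(\mathcal N_s+\Lambda_s)^{-1}>0$. This holds first for $s>1/2$, and then at $s=1/2$ by continuity. Define
$$1+\mathcal A=2\Lambda^{1/2}G_{1/2}\Lambda^{1/2}.$$
Let $A^\circ$ be the compression of $\mathcal A$ to $H^3$, and put $\Phi^\circ=\Phi(A^\circ)$.

**Lemma 3.** *We have $1+A^\circ>0$ and $\|A^\circ\|\le3$. Moreover:*

1. *$A^\circ_{aa}$ and $(A^\circ WA^\circ)_{aa}-W$ are negligible;*
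2. *$A^\circ_{ab}(0,0)=\frac12+o(1)$ for $a\ne b$;*
3. *$\operatorname{tr}(WA^\circ)^3\ge c$;*
4. *$\Phi^\circ W-W$ is negligible, and $\langle x,\Phi^\circ x\rangle\le(1-c/D^2)|x|^2$ for $x\perp W$.*

*Proof.* We have $\mathcal A_{aa}=O(e^{-\ell/10})$. Together with $1+\mathcal A>0$, this gives the norm bound.

Since $\partial_s\mathcal N_s=0$ at $s=1/2$, we have $\partial_sG_s=-G_s\Lambda WG_s$ there. Comparing diagonal blocks gives
$$(\mathcal AW\mathcal A)_{aa}=W+O(e^{-\ell/10}).\tag{2.3}$$
The part of $W$ outside $H$ has negligible trace. This proves (1) and the first claim of (4).

Parametrize two lines joined by a seam in the same direction, starting at the feet of the seam. The distance $d$ between their points $t,t'$ satisfies
$$\cosh d=\cosh(t-t')+\frac{\cosh t\cosh t'}{\cosh(\ell/2)-1}.$$
Put $\rho=\big||t|-\ell/4\big|$. If $|t|<\ell/4$, then $0\le d-|t-t'|\le Ce^{-\rho}$. If $|t|>\ell/4$, the point $t$ is at distance at least $\rho-C$ from the other line. In both cases
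$$\int\big|g_{1/2}(d)-\mathbf 1_{|t|<\ell/4}\,g_{1/2}(|t-t'|)\big|\,dt'\le Ce^{-\rho/2}.$$
The double integral is thus $O(1)$. It changes the entries of $A^\circ$ by $O(\ell^{-1}\log^2n)=o(1)$. The two lines have opposite boundary orientations. We obtain (2), and also
$$|A^\circ_{ab}(-k,k+1)|=1/\pi+o(1).$$
In particular $\Phi^\circ_{k,k+1}\ge c$.

On $H$ we have $W\ge e^{-\pi\log^2n}$. So (2.3) gives $\Phi^\circ W\le(1+\varepsilon)W$ entrywise, with $\varepsilon$ negligible. Writing $x_k=h_kW_k$,
$$(1+\varepsilon)|x|^2-\langle x,\Phi^\circ x\rangle\ge\tfrac12\sum_{k,k'}\Phi^\circ_{kk'}W_kW_{k'}(h_k-h_{k'})^2\ge c\sum_kW_kW_{k+1}(h_{k+1}-h_k)^2 .$$
Since $W_k$ decreases in $|k|$, Cauchy–Schwarz bounds the last sum below by $D^{-2}|x-h_0W|^2$. This proves (4).

Up to a negligible error, $\operatorname{tr}(WA^\circ)^3$ is a sum of six terms of the form
$$8\operatorname{tr}(\Lambda W\,G_{12}\,\Lambda W\,G_{23}\,\Lambda W\,G_{31}),\qquad G=G_{1/2}.$$
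The function $|\Gamma(3/4+i\xi/2)|^2$ is a positive multiple of the Fourier transform of $(\cosh t)^{-3/2}$. By (2.2), all the kernels in this trace are therefore positive. The midpoints of the three long sides of a hexagon are a bounded distance apart, and their unit neighbourhoods contribute at least $c$. This proves (3). ∎

Put $q=2(1+A^\circ)^{-1}-1$. Let $Q^\circ$ be the direct sum of $n/3=2g-2$ copies of $q$, acting on $H^n$.

**Lemma 4.** *Glue all $n$ cuffs in pairs. Suppose $Q^\circ[f]\ge\gamma^2\|f\|^2$ for every matched $f\in H^n$ with $f\perp e$. Then the resulting surface has $\lambda_1\ge\frac14+c\gamma^2$. In particular it is connected and has genus $g$.*

*Proof.* We may assume $\lambda_1\le0.3$. Take a $\lambda_1$-eigenfunction orthogonal to the constants. Add a constant so that its total integral over the cuffs vanishes, and normalize the result $u$ in $L^2$. Then $\int|\nabla u|^2\le\lambda_1$. Write $f=\Lambda^{1/2}u|_{\rm cuffs}=f_0+f_1$, with $f_0\in H^n$ and $f_1\perp H^n$. The vector $f_0$ is matched and orthogonal to $e$.

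Let $M=\sup|u|$. The eigenfunction is bounded by $2M$. Apply interior analytic estimates in the hyperbolic plane. They give $|\nabla u|\le CM$, and they extend $u$ along each cuff to a complex strip of fixed width, with bound $CM$. So $\|f_1\|$, and the supremum of the high-frequency part of $u|_{\rm cuffs}$, are negligible multiples of $M$.

Also $|u|\ge M/2$ on some ball of fixed radius. If this ball meets a cuff, then $M\lesssim\|f_0\|$. Otherwise it is an embedded disc in one pair of pants, and $M\le C$. Thus $\|f_1\|$ is a negligible multiple of $1+\|f_0\|$.

By area, every point of $\mathcal P$ lies within $\operatorname{arcosh}2$ of the boundary. Integrate $u(r)^2\le2u(0)^2+2r\int_0^r|u'|^2$ along shortest segments from the boundary. This gives
$$1\le4\sum_{\rm cuffs}\int u^2+3\lambda_1,$$
so $\|f_0\|\ge c$. Finally,
$$\lambda_1-\tfrac14\ge\sum_{\rm pants}\mathcal N_{1/2}[u|_{\partial\mathcal P}]=2(1+\mathcal A)^{-1}[f]-\|f\|^2\ge Q^\circ[f_0]-\|f_1\|^2\ge c\gamma^2,$$
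where $\mathcal A$ acts on each pair of pants. ∎

## 3. States

Let $Q$ be a quadratic form on $H^m$, where $m$ is the number of free cuffs. Let $R$ be a positive even multiplier with $Q+R>0$. The *state* of $(Q,R)$ is
$$A=2R^{1/2}(Q+R)^{-1}R^{1/2}-1>-1 .$$
Then $R^{-1/2}QR^{-1/2}=(1-A)(1+A)^{-1}$. So $\|A\|<1$ implies $Q>0$. Write $a_i=A_{ii}$ and $t_i=|a_i|$.

Gluing a pair $I=\{i,j\}$ replaces $Q$ by $Q^+$, its minimum over $f_i,f_j$ subject to $f_j=\sigma f_i$. The multiplier $R$ is unchanged. Put $\bar\sigma=\begin{pmatrix}0&\sigma\\ \sigma&0\end{pmatrix}$.

**Lemma 5.** *Suppose $b=|A_{ij}|+t_it_j\le1/100$. Then the minimum exists and $Q^++R>0$. The new state is the restriction to the remaining cuffs of*
$$A+ATA,\qquad T=(\bar\sigma-A_{II})^{-1}=\sum_{r\ge0}(\bar\sigma A_{II})^r\bar\sigma,$$
*where $T$ is extended by zero. Moreover,*
$$T_{ii}=\sigma a_j\sigma+O(t_jb),\qquad T_{ij}=\sigma+\sigma A_{ji}\sigma+O(t_it_j+b^2).\tag{3.1}$$
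*The terms with $r\ge4$ sum to $O((1+t_i+t_j)b^2)$.*

*Proof.* The series is dominated blockwise by the geometric series of $\begin{pmatrix}|A_{ij}|&t_j\\t_i&|A_{ij}|\end{pmatrix}$. This gives convergence and the estimates.

Rescale so that $R=1$, and assume $t_j\le t_i$. Let $f_j=\sigma f_i$. Take $x=(\varepsilon f_i,f_j)$, supported on $I$, with $\varepsilon=1/(1+t_i)$. Then
$$(1+A)^{-1}[f]\ge2\langle x,f\rangle-(1+A)[x]\ge\big(1+\varepsilon(1-2|A_{ij}|-t_j-t_it_j)\big)|f_i|^2 .$$
Hence $Q[f]+\|f_{I^c}\|^2=2(1+A)^{-1}[f]-2|f_i|^2$ is positive definite on matched vectors. This proves the first claim.

Write $f=(1+A)x$, so that $Qf=(1-A)x$. Matching and stationarity together say $x_I=\bar\sigma(Ax)_I$, that is, $x_I=TA_{II^c}x_{I^c}$. Substitution gives $Q^+(1+A^+)=1-A^+$ for the stated matrix $A^+$. ∎

### Two initial states

For small $x\ge0$, let $\Sigma_x$ be the inverse of a diagonal block of $(q+1+2xW)^{-1}$. It is a Schur complement, so it is concave in $x$. By Lemma 3(1), $\Sigma_0=2$ and $\Sigma_0'=4W$, up to negligible errors. Therefore
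$$\Sigma_x\le2(1+2xW)+\text{negligible},\qquad \Sigma_x=2(1+2xW)+O(x^2)+\text{negligible}.\tag{3.2}$$

The *main state* $A$ and the *auxiliary state* $\hat A$ are those of
$$\begin{aligned}Q&=Q^\circ-\gamma^2+\beta\, ee^*/n,& R&=1+2\gamma W+\gamma^2,\\ \hat Q&=Q^\circ+(1+2\theta W-\hat R)+\beta\, ee^*/n,& (2\hat R)^{-1}&=\mathbb E\,\sigma\Sigma_\theta^{-1}\sigma .\end{aligned}$$
The last average is also taken over the three cuffs. By Lemma 3(2), we can choose $0\le\beta\le C$ so that $\langle e,Ae\rangle=0$. The $\beta$-term changes each state by an operator $-vv^*$ with $|v_i|^2\le C/n$.

By (3.2), $\hat Q-Q$ is a nonnegative multiplier. So is $(\hat Q+\hat R)-(Q+R)=2(\theta-\gamma)W$. Consequently, after any common sequence of gluings,
$$\hat Q+\hat R\ge Q+R.\tag{3.3}$$

For a state, put $S=\sum_i\mathbb E\,\sigma a_i\sigma$. This is an even multiplier.

**Lemma 6.** *Let $x=\gamma$ for the main state and $x=\theta$ for the auxiliary state. Initially, each state satisfies*
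$$\|A\|\le C,\qquad t_i\lesssim\theta^2,\qquad |\langle e,Ae\rangle|\le C\theta n,\qquad |S|\lesssim n\gamma^2 .$$
*The top eigenvalue $\mu$ of $\Phi(A)$ satisfies $\Omega^{-C}x\le1-\mu\le\Omega^Cx$. The other eigenvalues are at most $1-c/D^2$. The unit top eigenvector $\omega\ge0$ has $\omega_0\gtrsim1$, and $\langle\omega,S\rangle\ge-O_*(1)$.*

*Proof.* Omit the $\beta$-term first. By (3.2), the main state has $0\le a_i\le C\gamma^2$. The auxiliary state has $a_i=O(\theta^2)$ and $S=0$. On each pair of pants the state is
$$A^\circ-x(A^\circ WA^\circ-W)+O(x^2).$$
Hence $\Phi=\Phi^\circ+O_*(x)$ and
$$\langle W,\Phi W\rangle=|W|^2-\tfrac{2x}3\operatorname{tr}(WA^\circ)^3+O_*(x^2).$$
Lemma 3(3), (4) and perturbation of a simple eigenvalue give the spectral claims, with $\omega=W/|W|+O_*(x)$.

The $\beta$-term changes $S$ by $O_*(1)$ and $\Phi$ by $O_*(1/n)$. Finally, $\|\hat A-A\|\le C\theta$ gives the bound on $\langle e,\hat Ae\rangle$. ∎

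## 4. One random step

For a state on $m\ge n^{1/5}$ cuffs, write $\Phi=\Phi(A)$ and
$$L=1+\|A\|,\quad F=\operatorname{tr}A^2,\quad y=Ae,\quad N=\|y\|^2/m,\quad\bar y=\langle e,y\rangle/m .$$
To control the diagonal blocks, put
$$\varphi(t)=\Big(\frac{\log(\Omega+t^2)}{\log\Omega}\Big)^{\delta\log n},\qquad\Psi_X=\sum_i\operatorname{tr}(Xa_i^2)\,\varphi(t_i),\qquad\Psi=\Psi_1 .$$
Let $\zeta\le n^{-10\delta}$ and $Z=\zeta\sqrt m$. Call the state *$\zeta$-regular* if
$$L+\Psi\le Z,\quad F\le2Dm,\quad|S|\le\sqrt m,\quad N\le\Omega^{1/5},\quad|\bar y|\le\tfrac12 .$$
Since $\Psi\le n$, a regular state has $\max_it_i\lesssim1$.

In this section we have one or two $\zeta$-regular states on the same cuffs. Fix $\mathfrak f\lesssim m$ with $1+F+\Psi^2\lesssim\mathfrak f$ for each of them. Write $\operatorname{abs}(Y)=(Y^*Y)^{1/2}$ and
$$\tau_p=\mathfrak f+\operatorname{tr}\operatorname{abs}(A)^p\qquad(p\ge2).$$
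Then $\tau_2\lesssim\mathfrak f$, $L^p\lesssim\tau_p$, and $\tau_p\lesssim\tau_{p+1}\le L\tau_p$.

For $i\ne j$, let $b_{ij}$ be the sum of $|A_{ij}|+t_it_j$ over the states. The pair is *admissible* if $b_{ij}\le1/100$.

**The step.** Choose an admissible ordered pair with probability proportional to $1-K_{ij}$. Glue it with an independent uniform twist. Either $K=0$, in which case we put $\kappa=0$, or $\mathfrak f=m$ and $K$ is a real symmetric matrix such that, for some $\kappa\ge1$,
$$\begin{gathered}|K_{ij}|\le n^{-10\delta},\qquad|K_{ij}|\le\kappa b_{ij}\ \ (i\ne j),\qquad\|K\|\le2\kappa Z,\\ \kappa\zeta\le n^{-10\delta},\qquad \kappa t_i\le1\ \text{ whenever row $i$ of $K$ is nonzero.}\end{gathered}\tag{4.1}$$
We write $\Delta$ for the change of a quantity in this step.

### Words

A *word of weight $w$* is an operator $\mathcal W=\operatorname{abs}(A)^{1/2}\,Y\operatorname{abs}(A)^{1/2}$. Here $Y$ is a product of $w$ factors $\operatorname{abs}(A)^{1/2}X\operatorname{abs}(A)^{1/2}$ with $\|X\|\lesssim1$, and of factors $\operatorname{sgn}A$. The main example is $AX_1A\cdots X_wA$. All weights below are bounded by a constant.

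**Lemma 7.** *Let $\mathcal W$ have weight $w$.*

1. *We have $|\mathcal W_{ij}|\lesssim L^w$.*
2. *The quantities $\max_j|\mathcal W_{ij}|^2$ and $\sum_j|\mathcal W_{ij}|^2$ are $\lesssim$ the norms of the $(i,i)$ blocks of words of weights $2w$ and $2w+1$, respectively.*
3. *If $f_i$ is a product of norms of $(i,i)$ blocks of words, of total weight $r\ge1$, then $\sum_if_i\lesssim\tau_{r+1}$.*

*Proof.* Since $A\ge-1$, we have $\operatorname{abs}(A)\le A+2$. Hence $\|\operatorname{abs}(A)^{1/2}x\|\lesssim1$ for every unit vector $x$ on one cuff. This gives (1) and (2).

For $\rho\ge1$, Cauchy–Schwarz, Jensen's inequality and Hölder's inequality for traces give
$$\sum_i|\mathcal W_{ii}|^\rho\lesssim\operatorname{tr}\Big(\operatorname{abs}(A)\big(\operatorname{abs}(Y)^\rho+\operatorname{abs}(Y^*)^\rho\big)\Big)\lesssim\operatorname{tr}\operatorname{abs}(A)^{w\rho+1}.$$
Take $\rho=r/w$ for each factor of positive weight, and apply Hölder's inequality in $i$. ∎

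In particular, with $V_i=\sum_j|A_{ij}|^2$,
$$V_i\lesssim L,\qquad\sum_iV_i^2\lesssim\tau_3\lesssim mL,\qquad\sum_jb_{ij}^2\lesssim Z,\qquad\sum_{i,j}b_{ij}^2\lesssim\mathfrak f.\tag{4.2}$$
The indicator of inadmissibility is at most $10^4b_{ij}^2$. So the normalizing constant of the step is $m^2(1+O_*(m^{-1/2}))$.

### Traces

For an operator $Y$ on $H^m$, let $Y^{00}$ be the $m\times m$ matrix $(Y_{ij}(0,0))$. Define the multiplier $J$ by
$$\operatorname{tr}(XJ)=2m^{-2}\operatorname{tr}\big(K\,(AXA)^{00}\big)\quad\text{for all multipliers }X.$$
Then $|J|\lesssim\kappa Z/m$.

**Lemma 8.** *We have*
$$\mathbb E\Delta S=\tfrac2m(\Phi-1)S-J+O_*(Z/m),\qquad\mathbb E|\Delta S|^2\lesssim\zeta^2,\tag{4.3}$$
$$\mathbb E\Delta(m\Phi)=2\Phi^2-4\Phi+O_*\Big(\frac{\zeta\mathfrak f+L\sqrt N+\Psi}m\Big),\qquad\mathbb E|\Delta(m\Phi)|^2\lesssim Z^2.\tag{4.4}$$
*If $\mathfrak f=m$, $3\le p\le2000$, and $X$ is a multiplier with $\|X\|\lesssim1$, then*
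$$\begin{aligned}\mathbb E\Delta\operatorname{tr}(XA)^p={}&\frac{2p}m\operatorname{tr}\big((\Phi X-X)A(XA)^{p-1}\big)\\&+\frac1m\,O_*\Big(n^{-\delta}\tau_p+\tau_{p-1}+\frac1m\sum_{r=3}^{p-1}\tau_r\tau_{p+2-r}\Big).\end{aligned}\tag{4.5}$$

*Proof.* Each coordinate in question has the form $\mathcal T=\operatorname{tr}(X_1A\cdots X_pA)$, with multipliers $X_r$. We have $p=1$ in (4.3) and $p=2$ in (4.4). The new value is
$$\operatorname{tr}\prod_r(X_r-X_r\mathbf 1_I)(A+ATA).$$
Expand this product, and replace each $T$ by the first four terms of its series.

We obtain $\mathcal T$ plus a bounded number of *monomials*. A monomial is a cyclic product in which blocks of words, indexed by $\{i,j\}$, alternate with connectors. A connector is either $\sigma$, which changes the index, or a *removal* $-X_r$, which keeps it. The total weight is $p$ minus the number of removals.

First take $K=0$, and average over all pairs with weight $m^{-2}$. The errors from truncating $T$, and from including inadmissible pairs, are bounded by $b_{ij}^2$ times products of blocks of total weight at most $p$. Call a factor $b_{ij}$, or an off-diagonal block, a *link*. There are six cases.

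**(a) At least two links.** Split the product in two. One part holds one link and the diagonal blocks at $j$. The other part holds the rest. Let their weights be $r$ and $s$.

By Cauchy–Schwarz, Lemma 7 and (4.2), the mean absolute value is $\lesssim m^{-2}(\beta_r\beta_s)^{1/2}$. Here $\beta_0=\mathfrak f$, and $\beta_r=Z\tau_{2r+1}$ for $r\ge1$. This bound is always
$$\lesssim Z^p\mathfrak f/m^2.\tag{4.6}$$
If $\mathfrak f=m$ and $p\ge2$, we may enlarge the weights so that $r+s=p$, and assume $r\ge s$. Then $\beta_r\lesssim Z\tau_pL^{2r+1-p}$ and $\beta_s\lesssim ZmL^{2s-1}$. So the bound is also
$$\lesssim\zeta\tau_p/m.\tag{4.7}$$
In the remaining cases, terms with $i=j$ may be added within the errors claimed.

**(b) One link, and diagonal blocks at both indices.** Let the link have weight $w$. Expand in Fourier entries and use the operator norm of its word. This gives the bound $m^{-2}L^{w+1}\|f\|\|f'\|$, where $f_i$ and $f'_j$ are the products of the diagonal blocks.

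Such a product has $\|f\|^2\lesssim\tau_3L^{2r-2}$ if its weight is $r\ge1$. It has $\|f\|^2\lesssim\Psi$ if $r=0$. The contribution is therefore $\lesssim\zeta L^p/m$, plus $L^{p-1}\tau_3/m^2$ when $p\ge2$. The latter term is $\lesssim\zeta\tau_p/m$ for $p=2,3$, and $\lesssim\tau_{p-1}\tau_3/m^2$ for $p\ge4$.

**(c) One link, and no diagonal block at one index, say $j$.** There is then exactly one $\sigma$, and every other connector is a removal. Averaging the twist and summing over $j$ applies the link's word to $e$. Now $\|\mathcal We\|\lesssim L^w\|y\|$.

If there is a removal, the contribution is $\lesssim L^{p-1}\sqrt N/m$. Otherwise it is $m^{-2}\langle e,\mathcal We\rangle\lesssim L^{p-1}N/m$.

**(d) No link, both indices occur, and one of them has weight zero.** Call that index $j$. If $a_j$ is the only block at $j$, its two neighbours are the only $\sigma$'s. Averaging and summing over $j$ then produces $S$. Otherwise there is a factor $t_j^2$, whose sum is at most $\Psi$.

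If the weight at $i$ is positive and $p\ge2$, the contribution is $\lesssim\tau_{p+1}\sqrt m/m^2\lesssim\zeta\tau_p/m$. If both weights vanish, a removal forces two blocks at one index, and the contribution is $\lesssim\Psi\sqrt m/m^2$.

For $p=1$, the monomial $\operatorname{tr}((AXA)_{ii}\sigma a_j\sigma)$ and its mirror image give $\frac2m\operatorname{tr}(X\,\Phi S)$. The others are $\lesssim Z/m$.

**(e) No link, and positive weights $r,s$ at the two indices.** The contribution is $\lesssim\tau_{r+1}\tau_{s+1}/m^2$. This is an allowed error unless the weights are $p-1$ and $1$.

In that case there is no removal. If there are more than two blocks, the index of weight one carries a factor $a$. The contribution is then $\lesssim\tau_p(\tau_3\Psi)^{1/2}/m^2\lesssim\zeta\tau_p/m$.

The monomials with two blocks are $\operatorname{tr}(\mathcal W_{ii}\,\sigma(AX_rA)_{jj}\sigma)$ and their mirror images. By (2.1), they give $\frac2m\mathcal T$ with $X_r$ replaced by $\Phi X_r$. There is one such term for each $r$ if $p\ge3$, and one in total if $p=2$.

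**(f) Only one index occurs.** All connectors are removals. Single removals give $-\frac{2p}m\mathcal T$. Multiple removals contribute $\lesssim\Psi/m$ if $p=2$, and $\lesssim\tau_{p-1}/m$ if $p\ge3$.

These cases give the three means when $K=0$. The normalizing factor $1+O_*(m^{-1/2})$ stays within the stated errors.

**The bias.** Now multiply a monomial by $K_{ij}$. If the monomial has a link, then $K_{ij}/\kappa$ serves as a second link. If it has none, use $\|K\|\lesssim\kappa Z$ as in (b). An index that does not occur can be treated as having weight one, since there is then a removal. Either way we get $\kappa$ times the bounds (4.6) and (4.7). This suffices for $p\ge2$.

For $p=1$ we argue as follows.

* With two links, use $|K_{ij}|\le1$.
* With one link and a factor $a_i$ or $a_j$, use $\kappa t_i,\kappa t_j\le1$.
* With no link, the operator norm bound is $\lesssim\kappa Z(mZ\cdot Z)^{1/2}/m^2$.

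Each of these is $O_*(Z/m)$. Only $\operatorname{tr}(\sigma(AXA)_{ij})$ and its mirror image remain, and they give $-J$.

**Second moments.** The square of a term with a link is covered by (4.6), with $2p$ in place of $p$. For a term with no link, each index contributes a mean square $\lesssim Z^{2r-1}$ if its weight is $r\ge1$. It contributes $\lesssim Z/m$ if it occurs with weight zero. The totals are $O_*(\zeta^2)$ for $p=1$ and $O_*(Z^2)$ for $p=2$. ∎

### Row sums and diagonal blocks

**Lemma 9.** *Let $X$ be an even multiplier with $1\le X\le\log^{10}n$, and put $z=y-e$. Then*
$$\mathbb E\Delta(\bar y^2)\le O_*(m^{-3/2}),\tag{4.8}$$
$$\mathbb E\Delta\big(X[y]\big)\le\tfrac2m\big((\Phi X)[z]-2X[y]\big)+O_*\big(\zeta+\max|K_{ij}|\big),\tag{4.9}$$
$$\mathbb E\Delta\Psi_X\le\frac2m\Psi_{\Phi X-X}+\frac{\Psi}{m\log n}+O_*\Big(\frac{n^{6\delta}\tau_3}{m^2}+\frac Nm\Big).\tag{4.10}$$

*Proof.* We first show that, as an operator on $H^m$,
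$$\mathbb ET=2m^{-2}ee^*+O_*(m^{-3/2}).\tag{4.11}$$
By (3.1), the $i$th diagonal block of $m^2\mathbb ET$ is
$$\lesssim|S|+1+(1+\kappa)\sum_jt_jb_{ij}\lesssim\sqrt m .$$
Off the diagonal, the unweighted term $\sigma$ gives the main term. The matrices with entries $\mathbb E\sigma A_{ji}\sigma$, $t_it_j$ and $b_{ij}^2$ have norm $\lesssim Z$, the last by Schur's test. The terms containing $K$ have norm $\lesssim\kappa Z\le\sqrt m$. This proves (4.11).

**Row sums.** Since $\bar\sigma e_I=e_I$, the new $y$ is the restriction of $y+ATz$. For the same reason, $\Delta\langle e,z\rangle=\langle z,Tz\rangle$.

By (4.11) and (3.1), this last increment has mean $2(\bar y-1)^2+O_*(m^{-1/2})$. Its second moment is
$$\lesssim\mathbb E\big(|z_i|^2|z_j|^2+t_j^2|z_i|^4\big)\lesssim1+\Psi .$$
As $\langle e,z\rangle=m(\bar y-1)$, we get
$$\mathbb E\Delta(\bar y^2)=\frac{4\bar y^2(\bar y-1)}{m-2}+O_*(m^{-3/2}),$$
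which gives (4.8).

Put $\rho=AXA$. Then
$$\Delta(X[y])\le-X[y_I]+2\langle Xy,ATz\rangle+\rho[Tz]-2\langle Xy_I,A_{II}Tz\rangle .$$
Up to the error in (4.9), the first term has mean $-\frac2mX[y]$. By (4.11), the second has mean $\frac4m(\bar y-1)X[y]\le-\frac2mX[y]$.

For the third term, use $(Tz)_i=\sigma z_j+O_*(t_j|z_i|+b_{ij}|z_j|)$. Its leading part $\rho_{ii}[\sigma z_j]+\rho_{jj}[\sigma z_i]$ has mean at most $\frac2m(\Phi X)[z]$, up to the same error. Everything else is bounded by the following expressions and their mirror images:
$$\begin{gathered}V_i\big(t_j|z_i||z_j|+t_j^2|z_i|^2+b_{ij}|z_j|^2\big),\qquad|\rho_{ij}|\big(|z_i||z_j|+t_j|z_i|^2\big),\\|y_i|\big(t_i|z_j|+b_{ij}|z_i|\big).\end{gathered}$$
Each has mean $O_*(\zeta)$ by Cauchy–Schwarz. Here we use (4.2), $\|z\|^2\lesssim m$, $\sum_{i,j}|\rho_{ij}|^2\lesssim mL^2$, and $\sum_j|\rho_{ij}|^2\lesssim L^3$. This proves (4.9).

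**Diagonal blocks.** Let $h(a)=\operatorname{tr}(Xa^2)\varphi(|a|)$. At a point with $|a|=t$,
$$|\nabla h|\le(\log n)^C\,t\varphi(t),\qquad|\nabla^2h|+|\nabla^3h|\lesssim\varphi(t).$$
Write $\varphi_l=\varphi(t_l)$ and $u_{li}=|A_{li}|^2$. For $l\notin I$, the increment of $a_l$ is $d=(ATA)_{ll}=d_1+d_2+d_3$, where
$$\begin{gathered}d_1=A_{li}\sigma a_j\sigma A_{il},\qquad d_2=A_{lj}\sigma a_i\sigma A_{jl},\\|d_3|\lesssim\sqrt{u_{li}u_{lj}}+b_{ij}(u_{li}t_j+u_{lj}t_i).\end{gathered}$$

Positivity of $1+A$ gives $\|A_{li}\|^2\le(1+t_l)(1+t_i)$. Put $t_*=\max(t_l,t_i,t_j)$. Every argument of $h$ below then has norm $t\le C\sqrt D(1+t_*)^3$. So $\Omega+t^2\le(\Omega+t_*^2)^4$, and hence
$$\varphi(t)\le n^{2\delta}\varphi_*,\qquad\varphi_*:=\varphi_l+\varphi_i+\varphi_j .$$
Taylor's formula, applied first to $d\mapsto h(a_l+d)-h(d)$, gives
$$\begin{aligned}h(a_l+d)\le{}&h(a_l)+\nabla h(a_l)\cdot d+h(d_1)+h(d_2)\\&+n^{2\delta}\varphi_*\,O_*\big(t_l|d|^2+|d_1||d_2|+|d_3|(|d_1|+|d_2|+|d_3|)\big).\end{aligned}\tag{4.12}$$

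From (4.2), $\varphi_l\lesssim1+t_l^2\varphi_l$, and $\sum_lt_lV_l\lesssim\zeta m$, we obtain
$$\begin{aligned}\mathbb E\sum_l\varphi_*u_{li}u_{lj}&\lesssim(\tau_3+L^2\Psi)/m^2,\\ \mathbb E\sum_l\varphi_*u_{li}t_j^2&\lesssim\Psi/m,\\ \mathbb E\sum_l\varphi_*u_{li}t_j^2\,(t_l+t_i+b_{ij}^2)&\lesssim\zeta\Psi/m.\end{aligned}\tag{4.13}$$
Use $|d_3||d_1|\le n^{-4\delta}|d_1|^2+n^{4\delta}|d_3|^2$, and likewise for $d_2$. The second line of (4.12) then contributes
$$O_*\big(n^{-2\delta}\Psi/m+n^{6\delta}\tau_3/m^2\big).\tag{4.14}$$

If $t_l+t_i\le n^{-2\delta}$, then $\|A_{li}\|\le1+n^{-2\delta}$, and so
$$h(d_1)\le\big(1+O_*(n^{-2\delta})\big)\,\varphi_j\operatorname{tr}(XA_{li}\sigma a_j^2\sigma A_{il}).$$
Otherwise $h(d_1)\lesssim n^{4\delta}\varphi_*u_{li}t_j^2(t_l+t_i)$. By (2.1) and (4.13), the terms $h(d_1)+h(d_2)$ contribute at most $\frac2m\Psi_{\Phi X}$, up to (4.14). Deleting the blocks $i,j$ contributes $-\frac2m\Psi_X$, up to (4.14).

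It remains to treat the linear term. Including $l\in I$ costs $\lesssim\mathbb E\,t_i^2\varphi_ib_{ij}\lesssim\zeta\Psi/m$. By (4.11),
$$|\mathbb E(ATA)_{ll}|\le2|y_l|^2/m^2+O_*(V_lm^{-3/2}).$$
The second part contributes $\lesssim(\sqrt{\Psi\tau_3}+L\Psi)m^{-3/2}$, which is within (4.14). For the first part, note that $t_l\varphi_l\le2\Omega^{1/3}+\Omega^{-1/3}\Psi$. Since $N\le\Omega^{1/5}$, it contributes at most $O_*(N/m)+\Psi/(2m\log n)$. This proves (4.10). ∎

## 5. Proof of Theorem 1

The number $m$ of free cuffs decreases in steps of two. Say that a nonnegative adapted process $\mathcal Z_m$ has *drift at most $\alpha_m$* if
$$\mathbb E[\mathcal Z_{m-2}\mid\text{past}]\le\Big(1+\frac2{m\log n}\Big)\mathcal Z_m+\alpha_m$$
before a given stopping time. Here the $\alpha_m\ge0$ are deterministic.

With probability $1-o(1)$, such a process satisfies
$$\mathcal Z_m\le\Omega^{1/100}\Big(\mathcal Z_{\rm start}+\sum_{m'\ge m/2}\alpha_{m'}\Big)\tag{5.1}$$
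up to and including the stopping time. Indeed, the product of the factors $1+2/(m\log n)$ is bounded. So (5.1) follows from the maximal inequality for nonnegative supermartingales, applied once for each of the $O(\log n)$ dyadic ranges of $m$.

We also need a vector version. Suppose a vector starts at zero. Suppose each step applies a deterministic linear contraction, and then adds a term with conditional mean at most $\alpha_m$ in norm and conditional variance at most $v_m$. Apply (5.1) to the squared norm of the part generated by the centred increments. With probability $1-o(1)$, the vector has norm
$$\lesssim\sum_{m'\ge m/2}\alpha_{m'}+\Big(\sum_{m'\ge m/2}v_{m'}\Big)^{1/2}.\tag{5.2}$$

Let $m_0,m_1,m_2$ be the even integers nearest to $n^{0.74}$, $n^{0.67}$ and $n^{0.224}$.

### 5.1. The first stage: from $n$ to $m_1$

We follow both states while $m\ge m_0/2$, and only the main state afterwards. Put
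$$\nu=n/m,\qquad\mathfrak f=m,\qquad Z=n^{0.001}\nu,\qquad\zeta=Z/\sqrt m\le Cn^{-0.004}.$$
For each state, let $\Phi_n$ be the initial value of $\Phi$, and define
$$\Phi_m=\tfrac mn\,\Phi_n\big(1-(1-\tfrac mn)\Phi_n\big)^{-1}.$$
This matrix is symmetric, has nonnegative entries, and has norm at most $1$. It satisfies
$$(m-2)\Phi_{m-2}-m\Phi_m=2\Phi_m^2-4\Phi_m+O(1/m).$$
By Lemma 6,
$$\|\Phi_m\|\lesssim\frac m{nx},\qquad\big\|\Phi_m|_{\omega^\perp}\big\|\lesssim\frac mn,\tag{5.3}$$
where $x=\gamma$ or $\theta$ according to the state.

We stop the process if one of the following conditions fails for a state being followed.

* **(H1)** The state is $\zeta$-regular.
* **(H2)** $|\Phi-\Phi_m|\le n^{0.001}\zeta$.
* **(H3)** $\tau_p\le\Omega^{C_p}m\nu^{p-2}$ for $3\le p\le2000$.

The constants $0=C_2<C_3<C_4<\cdots$ are chosen below. The constants of Section 4 do not depend on them. By Lemma 6, all three conditions hold initially.

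For each state, define the principal part of $S$ by
$$S^\circ_n=S_n,\qquad S^\circ_{m-2}=\big(1+\tfrac2m(\Phi_m-1)\big)S_m^\circ-J .$$
We take $K=0$, except when $m_0/2<m\le m_0$ and the main state has $\langle\omega,S_m^\circ\rangle>0$. At those steps we use the following matrix.

**Lemma 10.** *Suppose $m_0/2<m\le m_0$ and both states satisfy (H1) and (H2). There is a matrix $K$ satisfying (4.1) with $\kappa=n^{0.1}$ such that, for the main state,*
$$\langle\omega,J\rangle\ge\Omega^{-C}\frac{\kappa}{\theta m}.$$

*Proof.* In this range $\zeta\asymp n^{-0.109}$. Put $B=A^{00}$, $\hat B=\hat A^{00}$, and $r=R_0/\hat R_0\in[1-C\theta,1]$. By (3.3),
$$M:=1+B-r(1+\hat B)\ge0 .$$
Also $M_{ii}\le C\theta+t_i+\hat t_i$. Define
$$\mathcal U=\{i:t_i+\hat t_i\le n^{-0.104}\},\qquad K=\kappa\,\mathbf 1_{\mathcal U}M\mathbf 1_{\mathcal U}.$$
Since $K\ge0$, all its entries are at most $2n^{-0.004}$ in absolute value. The other conditions in (4.1) are immediate.

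We need three estimates. First, $m/n\asymp n^{-0.26}$ exceeds $\gamma$ by a power of $n$. So the top eigenvalue of the main $\Phi_m$ is $1-o(1)$. By (5.3), (H2) and $\omega_0\gtrsim1$,
$$\sum_{i,j}B_{ij}^2=m\Phi_{00}\gtrsim m .$$
Second, (5.3) and (H2) for the auxiliary state give $\sum_{i,j}\hat B_{ij}^2\lesssim mn^{-0.005}$. Third, $|\mathcal U^c|\lesssim Zn^{0.208}$, so (4.2) gives
$$\sum_{i\notin\mathcal U}V_i\lesssim\big(Zn^{0.208}\cdot mZ\big)^{1/2}\lesssim mn^{-0.005}.$$

Together these give $\operatorname{tr}(KB)\ge\Omega^{-C}\kappa m$. On the other hand, $|S|,|\hat S|\le\sqrt m$ gives
$$\operatorname{tr}K\le\kappa\operatorname{tr}M\le C\kappa\theta m .$$
Finally, $(A\omega A)^{00}\ge\omega_0B^2$. By Cauchy–Schwarz,
$$\langle\omega,J\rangle\ge\frac{2\omega_0}{m^2}\operatorname{tr}(KB^2)\ge\frac{2\omega_0}{m^2}\,\frac{(\operatorname{tr}KB)^2}{\operatorname{tr}K}\ge\Omega^{-C}\frac\kappa{\theta m}.\qquad∎$$

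We now show that, with probability $1-o(1)$, conditions (H1)–(H3) hold up to and including the stopping time. The process then reaches $m_1$.

**The matrix $\Phi$.** Put $\Xi=m(\Phi-\Phi_m)$. By (4.4) and (H2),
$$\mathbb E\Delta\Xi=\tfrac2m\big((\Phi_m-1)\Xi+\Xi(\Phi_m-1)\big)+O_*(\zeta).$$
The linear part of the step is a contraction, and the variance is $O_*(Z^2)$. So (5.2) gives $|\Xi|\lesssim m\zeta$. This proves (H2), and also $F\le Dm\|\Phi\|\le2Dm$.

**The multiplier $S$.** Apply (5.2) to $S-S^\circ$, using (4.3) and (H2). We get
$$|S-S^\circ|\lesssim n^{0.002}\nu\lesssim n^{-0.003}\sqrt m .$$
For $m\ge m_0/2-2$, Lemma 6 and $|J|\lesssim\kappa Z/m$ give
$$|S^\circ|\lesssim n\gamma^2+n^{0.361}\lesssim n^{0.361}\lesssim n^{-0.009}\sqrt m .$$

Now consider $\langle\omega,S^\circ\rangle$ for the main state. It starts between $-O_*(1)$ and $O_*(n^{0.35})$. Each step multiplies it by a number in $[0,1]$ and subtracts $\langle\omega,J\rangle$.

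If the bias remained active throughout its window, Lemma 10 would subtract at least $\Omega^{-C}\kappa/\theta=\Omega^{-C}n^{0.355}$. So this component becomes nonpositive within the window. As $|J|\le1$, it is $O_*(1)$ from then on.

After the window, (5.3) shows that each step contracts the component orthogonal to $\omega$ by a factor $1-2/m+O_*(1/n)$. That component is therefore $\lesssim n^{0.361}m/m_0$. Thus $|S|\lesssim n^{-0.003}\sqrt m$ throughout.

**Weights.** For each state, define even multipliers backwards in time by
$$X_{m_1}=1,\qquad X_m=X_{m-2}+\tfrac2m\big(\Phi_mX_{m-2}-X_{m-2}+1\big).$$
Since $\Phi_m$ has nonnegative entries, $X_m\ge1$. Since $\|\Phi_m\|\le1$, we have $|X_m|\le C\sqrt D\log n\le\log^{10}n$. By (H2), $(\Phi-\Phi_m)X_{m-2}=O_*(n^{-0.003})$. In the step from $m$ to $m-2$ we apply Section 4 with $X=X_{m-2}$.

**Higher traces.** Put $\tilde A=X_m^{1/2}AX_m^{1/2}$, so that $\tilde A\ge-\log^{10}n$. Consider
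$$\mathcal Z_m=\operatorname{tr}\tilde A^p+2Dm\log^{10p}n\ \ge\ \operatorname{tr}\operatorname{abs}(A)^p .$$
The change in $X_m$ cancels the main term of (4.5), up to $O_*(n^{-\delta}\tau_p/m)$. It leaves the term
$$-\tfrac{2p}m\operatorname{tr}(X_m^{-1}\tilde A^p)\le O_*(1).$$
By (H3), the drift of $\mathcal Z_m$ is at most $\Omega^{C+2C_{p-1}}\nu^{p-2}$, with $C$ independent of $C_p$. Now (5.1) proves (H3), provided each $C_p$ is large enough in terms of $C_{p-1}$. Taking $p=2000$ gives $L\lesssim n^{0.0005}\nu$.

**Diagonal blocks.** By (4.10) and (H3), $\Psi_{X_m}$ has drift $O_*(n^{6\delta}\nu/m)$. Its initial value is $O_*(n\theta^4)=O_*(1)$. Hence $\Psi\lesssim n^{6\delta}\nu$, and $L+\Psi\le Z$.

**Row sums.** We have
$$(\Phi X)[z]\le(\Phi X)[y]+(\log n)^C\,m\,(1+\sqrt N).$$
By (4.9), the process $X_m[y]/m$ has drift at most $(\log n)^C\Omega^{1/10}/m$. It starts below $(\log n)^C$. So (5.1) gives $N\le\Omega^{0.12}$. By (4.8), $\bar y^2\lesssim\theta^2+m^{-1/2}$.

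This proves (H1). With probability $1-o(1)$, the process therefore reaches $m_1$. At that time, (5.3), (H2) and the bounds above give
$$F\lesssim n^{0.667},\quad\Psi\lesssim n^{0.331},\quad N\le\Omega^{0.12},\quad|S|^2/m\lesssim n^{-0.006},\quad\bar y^2\lesssim n^{-0.3}.\tag{5.4}$$

### 5.2. The second stage: from $m_1$ to $m_2$

Continue with the main state alone, with $K=0$ and $X=1$. Put $v=m/m_1$, so that $v\ge cn^{-0.446}$. Define
$$\bar F=n^{0.668}v^{3/2},\qquad\bar\Psi=n^{0.333}v^{4/5},\qquad\bar N=\Omega^{1/5}v^{1/10}.$$
Stop if one of the five quantities
$$F/\bar F,\qquad\Psi/\bar\Psi,\qquad N/\bar N,\qquad|S|^2/m,\qquad4\bar y^2\tag{5.5}$$
exceeds $1$.

Before this happens, the state is $\zeta$-regular with $\zeta=4n^{-0.001}v^{1/5}$. We may take $\mathfrak f=1+\bar F$. Moreover,
$$\|\Phi\|\le F/m\le\zeta^2,\qquad L\le1+\bar F^{1/2},\qquad\tau_3\lesssim1+\bar F^{3/2}.$$
Lemmas 8 and 9 give
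$$\begin{aligned}\mathbb E\Delta F&\le-\tfrac4mF+\tfrac1m\,O_*\big(\zeta(1+\bar F)+(1+\bar F^{1/2})\bar N^{1/2}+\bar\Psi\big),\\ \mathbb E\Delta\Psi&\le-\tfrac{2-o(1)}m\Psi+\tfrac1m\,O_*\big(n^{6\delta}(1+\bar F^{3/2})/m+\bar N\big),\\ \mathbb E\Delta\|y\|^2&\le-\tfrac4m\|y\|^2+O_*(\zeta),\\ \mathbb E\Delta|S|^2&\le-\tfrac3m|S|^2+O_*(\zeta).\end{aligned}$$

In each line the contraction is faster than the decrease of the corresponding threshold $\bar F$, $\bar\Psi$, $m\bar N$ or $m$. To compare the errors with the thresholds, note that throughout this stage
$$\frac\zeta{\bar F}+\frac{(1+\bar F^{1/2})\bar N^{1/2}}{\bar F}+\frac{\bar\Psi}{\bar F}+\frac{\bar N}{\bar\Psi}\lesssim n^{-0.02},\qquad\frac{1+\bar F^{3/2}}{m\bar\Psi}+\frac\zeta{\bar N}\lesssim n^{-0.001}.$$
Together with (4.8), this shows that each quantity in (5.5) has drift at most $n^{-\delta}/m$. By (5.4), each starts at a value at most $\Omega^{-0.08}$. By (5.1), with probability $1-o(1)$ none of them exceeds $1$, and the process reaches $m_2$.

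### 5.3. Closing the surface

Fix an outcome in which both stages succeed. At $m=m_2$,
$$\|A\|^2\le F\le\bar F\le Cn^{-0.001}<1 .$$
So the reduced form on the free cuffs is positive definite. That form was obtained by successive minimizations. Hence
$$Q^\circ[f]-\gamma^2\|f\|^2+\beta\langle e,f\rangle^2/n\ge0$$
for every $f\in H^n$ that is matched along the gluings made so far.

Glue the remaining $m_2$ cuffs in pairs arbitrarily. This only adds matching conditions, so the hypothesis of Lemma 4 holds. The resulting closed orientable surface is connected, has genus $g$, and satisfies
$$\lambda_1\ge\tfrac14+c\gamma^2=\tfrac14+c\,(6g-6)^{-0.65}.$$
This proves Theorem 1. ∎
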